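\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathrm{ll}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[The sharp threshold in the Foulon conjecture]{The sharp regularity threshold in the Foulon conjecture for 3-dimensional Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Foulon conjecture asserts that a volume-preserving Anosov flow on a closed $3$-manifold is algebraic if volume has maximal entropy. Gogolev recently proved it for $C^7$ flows. We show that the exact threshold is $C^5$. The conjecture holds as soon as the fourth derivatives of the flow have modulus of continuity $o(t|\log t|)$. It fails when $o$ is replaced by $O$: every transitive Anosov $3$-flow is orbit equivalent to a flow whose generator has Zygmund fourth derivatives and whose measure of maximal entropy is a $C^\infty$ volume. In the $C^\infty$ category we also remove the assumption that volume is preserved: a transitive Anosov $3$-flow has a smooth time change whose SRB measure maximizes entropy if and only if one of its weak foliations is smooth.
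\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Statement of the results}

Throughout, $M$ is a closed connected $3$-manifold and $X^t$ is an Anosov flow on $M$ with generator $X$. Its strong distributions are denoted by $E^s,E^u$ and its weak distributions by $E^{0s},E^{0u}$. By an \emph{algebraic flow} we mean the suspension of a hyperbolic automorphism of $\T^2$ under a constant roof, or a finite cover of the geodesic flow of a closed hyperbolic surface, run at constant speed.

We say that a map is $C^{k+\LL}$ (``little log-Lipschitz'') if it is $C^k$ and its $k$-th derivatives have modulus of continuity $o(t|\log t|)$ as $t\to0$. A map is $C^5_*$ if it is $C^4$ and its fourth derivatives are Zygmund functions; these have modulus of continuity $O(t|\log t|)$. Thus
$$
C^5\subset C^{4+\operatorname{Lip}}\subset C^{4+\LL},
\qquad C^5_*\subset C^r\ \text{ for all }r<5 .
$$

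\begin{theorem}\label{thm_rigid}
Let $X^t$ be a volume-preserving Anosov flow on $M$ of class $C^{4+\LL}$, for example of class $C^5$. If volume has maximal entropy, then the lift of $X^t$ to a finite cover is conjugate to an algebraic flow. If $X^t$ is $C^r$, the conjugacy is a $C^{r-\eps}$ diffeomorphism for every small $\eps>0$.
\end{theorem}

Immediately below this regularity there is no restriction even on the topological type of the flow.

\begin{theorem}\label{thm_flex}
Let $X_0$ be a $C^\infty$ Anosov vector field on $M$ which preserves a $C^\infty$ volume $\Omega$, and let $r<5$. There exist an $\Omega$-preserving Anosov vector field $X\in C^5_*$, arbitrarily $C^r$ close to $X_0$, and a positive function $\sigma\in C^\infty(M)$ such that the measure of maximal entropy of $X/\sigma$ is the normalization of the volume $\sigma\Omega$.

Consequently, every transitive Anosov flow on $M$ is orbit equivalent to the flow of a $C^5_*$ Anosov vector field whose measure of maximal entropy is a $C^\infty$ volume.
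\end{theorem}

Many hyperbolic $3$-manifolds carry transitive Anosov flows, and none carries an algebraic one. Hence the Foulon conjecture is true for $C^r$ flows if and only if $r\ge5$.

The subject begins with Katok's theorem that a negatively curved surface whose Liouville measure maximizes entropy has constant curvature~\cite{Kat}. Foulon extended it to contact Anosov flows and formulated the conjecture~\cite{Fou}. De Simoi, Leguil, Vinhage and Yang proposed to compare asymptotic expansions of periods and multipliers, and stated the result for $C^5$ flows~\cite{DSLVY}. Gogolev found that a term was missing from their expansion, and proved the conjecture for $C^7$ (indeed $C^{6+\operatorname{Lip}}$) flows by expanding to the next order~\cite{Go}. In the other direction, Parry's synchronization~\cite{Pa} produces non-algebraic examples, but it only makes them as regular as the weak distributions, that is, less than $C^2$~\cite{HK}.

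It is asked in~\cite[Question~2]{DSLVY} whether rigidity persists when the invariant volume is replaced by the SRB measure. Counterexamples of class $C^{1+\text{H\"older}}$ are given in~\cite{GS}. For smooth flows we have the following answer.

\begin{theorem}\label{thm_srb}
Let $X^t$ be a transitive $C^\infty$ Anosov flow on $M$. The following are equivalent:
\begin{enumerate}
\item the SRB measure of some $C^\infty$ time change of $X^t$ has maximal entropy;
\item at least one of $E^{0s}$ and $E^{0u}$ is $C^\infty$.
\end{enumerate}
In particular, if the SRB measure of $X^t$ has maximal entropy, then a finite cover of $X^t$ is orbit equivalent to an algebraic flow.
\end{theorem}

Orbit equivalence cannot be upgraded to smooth conjugacy here, because the dissipative flows of Ghys~\cite{Gh92} satisfy (2); see also~\cite{A12}.

For diffeomorphisms we obtain the sharp form of~\cite[Corollary~1.2]{Go}.

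\begin{corollary}\label{cor_torus}
Let $f$ be an area-preserving Anosov diffeomorphism of $\T^2$ with unstable Jacobian $J^uf$.
\begin{enumerate}
\item If $f$ is $C^{4+\LL}$ and $\log J^uf$ is cohomologous to a $C^{3+\LL}$ function, then $f$ is conjugate to a linear automorphism, with the same regularity of the conjugacy as in Theorem~\ref{thm_rigid}.
\item If $f$ is $C^\infty$, then $\log J^uf$ is always cohomologous to a function with Zygmund third derivatives.
\end{enumerate}
\end{corollary}

\subsection*{Organization}

Section~2 collects preliminaries, including a normal form whose proof is postponed to the appendix. Section~3 contains the asymptotic formulae behind Theorem~\ref{thm_rigid}. Sections~4 and~5 provide the nonlinear and the linear estimates for Theorem~\ref{thm_flex}. All four results are deduced in Section~6.

\subsection*{Comments}

The obstruction used for Theorem~\ref{thm_rigid} is the term of order $n^2\mu^{2n}$ found in~\cite{Go}. We reach it with fewer derivatives by normalizing the return map and its derivative cocycle separately.

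The number $5$ arises as follows. The weak distributions have almost two derivatives. Modulo coboundaries, the expansion rate can be computed from approximations of both of them with an error equal to the \emph{product} of the two errors, as for a Rayleigh quotient. Hence its cohomology class contains a function with almost four derivatives. Since the expansion rate involves $DX$, the non-smooth part of this function can be cancelled by a perturbation of $X$ with almost five derivatives.

Lemma~\ref{lemma_HK} is a uniform version of a theorem of Hurder and Katok~\cite{HK}. The contraction in Section~5 is of the kind used in~\cite{BT,GBL}. The slopes in the proof of Theorem~\ref{thm_srb} are analogues of the templates of~\cite{TZ,GLRH}, and Lemma~\ref{lemma_propagation} is an elementary relative of the results of~\cite{LP}. We do not determine the least regularity needed in Theorem~\ref{thm_srb}.

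\section{Preliminaries}

We refer to~\cite{FiH} for standard facts on Anosov flows, and to~\cite{LMM,J} for the regularity of solutions in the Livshits theorem. In particular, under the assumptions of Theorem~\ref{thm_rigid} a positive continuous invariant density is automatically $C^3$.

\subsection{Synchronization}

For a periodic orbit $\gamma$, let $T_\gamma$ be its period and let $\mu_\gamma<1<\lambda_\gamma$ be the moduli of its multipliers. The SRB measure of a transitive $C^2$ Anosov flow is the equilibrium state of minus the expansion rate of $E^u$, a potential of zero pressure~\cite{BR}. Two H\"older potentials have the same equilibrium state exactly when their difference is cohomologous to a constant. So the SRB measure has maximal entropy if and only if $\log\lambda_\gamma=hT_\gamma$ for all $\gamma$ and some constant $h$, which is then the topological entropy. Rescaling time, we may take $h=1$. We call a transitive flow \emph{synchronized} if
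$$
\log\lambda_\gamma=T_\gamma\quad\text{for all }\gamma .
$$
This property passes to connected finite covers. Recall also that a volume-preserving Anosov flow is transitive and that volume is its SRB measure.

In the rest of this section and in Section~3 we assume that $E^s$ and $E^u$ are oriented. Let $p$ be a periodic point, $\cT$ a small transversal at $p$, $F$ the return map and $\tau$ the return time. The weak foliations cut $\cT$ along \emph{stable} and \emph{unstable curves}.

\begin{lemma}\label{lemma_U}
Let $X^t$ be synchronized and $C^{k+1}$, $k\ge2$. There exist on $\cT$ a continuous vector field $U$ tangent to the unstable curves and a continuous $1$-form $\omega$ annihilating the stable curves such that
$$
\omega(U)=1,\qquad DF\,U=e^{\tau}\,U\circ F .
$$
Moreover, $U$ is $C^k$ along unstable curves and $\omega$ is $C^k$ along stable curves.
\end{lemma}

\begin{proof}
The line bundles $E^{0u}/\R X$ and $TM/E^{0s}$ are equivariantly isomorphic. By the Livshits theorem they carry a continuous norm which $DX^t$ multiplies by $e^t$. Let $U$ and $\omega$ represent the positive unit vector and covector.

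Let $e^b$ be the ratio of a Riemannian norm on $E^{0u}/\R X$ to this norm. Then $b\circ X^t-b+t$ is the logarithm of the Riemannian expansion. Hence it is $C^k$ in $t$ and along weak unstable leaves, uniformly for $|t|\le1$. Put $g=b\circ X^1-b$. For $z'$ on the strong unstable leaf of $z$,
$$
b(z')-b(z)=\sum_{n\ge1}\big(g(X^{-n}z')-g(X^{-n}z)\big),
$$
and the series converges in $C^k$ with respect to $z'$. So $b$ is $C^k$ along weak unstable leaves, which gives the claim for $U$. For $\omega$, use $TM/E^{0s}$ and sum into the future.
\end{proof}

\subsection{Passages}

Take coordinates $z=(x,y)$ on $\cT$ in which the $x$-axis and the $y$-axis are the stable and the unstable curve of $p$. Fix small nonzero $x_{\rm in}$ and $y_{\rm out}$. Let $\Gamma^u$ be the unstable curve through $(x_{\rm in},0)$ and $\Gamma^s$ the stable curve through $(0,y_{\rm out})$. By the local product structure, for each $n$ there is an orbit segment $z_i=(x_i,y_i)=F^i(z_0)$, $0\le i\le n$, which stays near $p$ and has $z_0\in\Gamma^u$ and $z_n\in\Gamma^s$. We call it the \emph{passage} of length $n$. As $n\to\infty$, we have $z_0\to(x_{\rm in},0)$ and $z_n\to(0,y_{\rm out})$. For a synchronized flow, Lemma~\ref{lemma_U} gives
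\begin{equation}\label{eq_identity}
\log\omega\big(DF^nU(z_0)\big)=\sum_{i=0}^{n-1}\tau(z_i).
\end{equation}

\subsection{Longitudinal Anosov cocycle}

Replacing $\cT$ by $\{X^{v(z)}z:z\in\cT\}$ replaces $\tau$ by $\tau+v\circ F-v$. If the return time is constant on both axes, then the transversal contains the local strong stable and unstable manifolds of $p$. In this case
$$
K(p)=\partial_x\partial_y\tau(0)
$$
is, up to a nonzero normalizing factor, the value of the longitudinal cocycle of Foulon and Hasselblatt on the orbit of $p$; see~\cite{FH} and~\cite[Lemma~2.2]{GRH}. Their theorem, combined with the Livshits theorem, reads as follows.

\begin{theorem}[{\cite[Theorem~3]{FH}}]\label{thm_FH}
Let $X^t$ be a $C^r$, $r\ge2$, volume-preserving Anosov flow on $M$ with $K(p)=0$ at all periodic points. Then $E^s\oplus E^u$ is $C^{r-1}$, and the flow is either contact or a constant-roof suspension.
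\end{theorem}

\subsection{A normal form}

The next proposition is proved in Appendix~\ref{app}. The frame in it is not required to be a coordinate frame.

\begin{proposition}\label{prop_normal}
Suppose that $F$ is $C^{4+\LL}$, preserves an area form with $C^2$ density, and has multipliers $\mu\in(0,1)$ and $\mu^{-1}$. Then there are a number $a$, coordinates $z=(x,y)$ of class $C^{3+\LL}$ and a $C^2$ frame of $T\cT$ near $p$ with the following properties.
\begin{enumerate}
\item $F(x,y)=(\mu xe^{P},\mu^{-1}ye^{Q})$, where $P=xy(-a+O(|z|))$ and $Q=xy(a+O(|z|))$.
\item For every $g\in C^{3+\LL}$ there are $v\in C^3$ and $\zeta\in C^{1+\LL}$ such that
$$
g+v\circ F-v=g(0)+xy\,\zeta,\qquad \zeta(0)=\partial_x\partial_yg(0).
$$
\item The matrix $N$ of $DF$ in the frame satisfies $N(0)=\operatorname{diag}(\mu,\mu^{-1})$ and
$$
\frac{N_{12}}{N_{22}}=-\mu^2x^2a_1,\qquad
\frac{N_{21}}{N_{22}}=y^2a_2,\qquad
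\log N_{22}=g_0+xy\,\zeta_0 .
$$
Here $a_1,a_2$ are continuous and equal to $a$ at the origin, $g_0\in C^{3+\LL}$ has $\partial_x\partial_yg_0(0)=2a$, and $\zeta_0\in C^2$ has $\zeta_0(0)=0$.
\end{enumerate}
\end{proposition}

By (2), in these coordinates $K(p)=\partial_x\partial_y\tau(0)$ whether or not $\tau$ is constant on the axes.

\section{Asymptotic formulae for the passages}

We work in the coordinates of Proposition~\ref{prop_normal} and set $c=x_{\rm in}y_{\rm out}\neq0$ and $I_n=x_0y_0$. All sums over $i$ run from $0$ to $n-1$. For two sequences we write $A_n\equiv B_n$ if there are constants $c_0,c_1$ such that
$$
A_n-B_n=c_0+c_1\mu^n+o(n^2\mu^{2n}).
$$

\begin{proposition}\label{prop_sums}
If $\zeta\in C^{1+\LL}$ and $g\in C^{3+\LL}$, then
$$
\sum_ix_iy_i\zeta(z_i)\equiv\zeta(0)\,nI_n,\qquad
\sum_ig(z_i)\equiv ng(0)+\partial_x\partial_yg(0)\,nI_n .
$$
\end{proposition}

\begin{proposition}\label{prop_mult}
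If $U$ and $\omega$ are as in Lemma~\ref{lemma_U} with $k=2$, then
$$
\log\omega\big(DF^nU(z_0)\big)\equiv-n\log\mu+2a\,nI_n-\tfrac12a^2c^2n^2\mu^{2n}.
$$
\end{proposition}

We first locate the passage.

\begin{lemma}\label{lemma_orbit}
Uniformly in $0\le i\le n$,
\begin{gather*}
x_i=x_{\rm in}\mu^i\big(1+O(n\mu^n)\big),\qquad
y_i=y_{\rm out}\mu^{n-i}\big(1+O(n\mu^n)\big),\\
x_iy_i=I_n+O(\mu^{2n}),\qquad I_n=c\mu^n+O(n\mu^{2n}).
\end{gather*}
Consequently, $\beta(z_0)\equiv0$ for $\beta\in C^2(\Gamma^u)$ and $\beta^*(z_n)\equiv0$ for $\beta^*\in C^2(\Gamma^s)$.
\end{lemma}

\begin{proof}
Since $P$ and $Q$ are small, $|x_i|\le C\theta^i$ and $|y_i|\le C\theta^{n-i}$ for some $\theta<1$. Hence $\sum_i(|P|+|Q|)(z_i)=O(n\theta^n)$, which gives $x_i=O(\mu^i)$ and $y_i=O(\mu^{n-i})$. The same sum is therefore $O(n\mu^n)$. The curves $\Gamma^u$ and $\Gamma^s$ are $C^2$ graphs over the $y$-axis and the $x$-axis, so $x_0=x_{\rm in}+O(\mu^n)$ and $y_n=y_{\rm out}+O(\mu^n)$. This proves the formulae for $x_i$, $y_i$ and $I_n$. Next, $(P+Q)(z_i)=O(\mu^n|z_i|)$ and $\sum_i|z_i|=O(1)$, so $x_iy_i=I_n(1+O(\mu^n))$. The last assertion follows by expanding $\beta$ in $y_0$ and $\beta^*$ in $x_n$.
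\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_sums}]
Write $\zeta=\zeta(0)+\zeta_1(x)+\zeta_2(y)+\zeta_3(x,y)$, where $\zeta_1,\zeta_2$ are $C^1$ and vanish at $0$, and
$$
\zeta_3(x,y)=\int_0^x\big(\partial_x\zeta(t,y)-\partial_x\zeta(t,0)\big)\,dt .
$$
For every $\eta>0$ we have $|\zeta_3|\le|xy|\big(\eta\log(1/|y|)+C_\eta\big)$. Since $\log(1/|y_i|)=O(n)$, it follows that $\sum_ix_iy_i\zeta_3(z_i)=o(n^2\mu^{2n})$. By Lemma~\ref{lemma_orbit},
$$
\sum_ix_iy_i\zeta_1(x_i)=c\mu^n\sum_{j\ge0}\zeta_1(x_{\rm in}\mu^j)+O(n\mu^{2n})\equiv0,
$$
and likewise for $\zeta_2$. Finally, $\sum_ix_iy_i=nI_n+O(n\mu^{2n})$. This proves the first formula. The second follows from Proposition~\ref{prop_normal}(2), because $v(z_n)-v(z_0)\equiv0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_mult}]
In the frame of Proposition~\ref{prop_normal} we have, up to a common sign, $U=e^\beta(u,1)$ and $\omega=e^{\beta^*}(-s,1)$. The functions $u,s$ are bounded, $\beta$ is $C^2$ on $\Gamma^u$, and $\beta^*$ is $C^2$ on $\Gamma^s$. Put $w_i=u(z_i)/x_i^2$. Then
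\begin{multline}\label{eq_product}
\log\omega\big(DF^nU(z_0)\big)=\beta(z_0)+\beta^*(z_n)+\sum_i\log N_{22}(z_i)\\
+\sum_i\log\big(1+a_2(z_i)x_i^2y_i^2w_i\big)+\log\big(1-s(z_n)x_n^2w_n\big).
\end{multline}
By Lemma~\ref{lemma_orbit} and Proposition~\ref{prop_sums}, the first three terms on the right add up to a sequence $\equiv-n\log\mu+2a\,nI_n$.

The invariance relation $u\circ F=(N_{11}u+N_{12})/(N_{21}u+N_{22})$ gives
$$
w_{i+1}=\frac{\big(1+O(|z_i|)\big)w_i-a_1(z_i)+O(|z_i|)}{1+a_2(z_i)x_i^2y_i^2w_i},\qquad w_0=O(1).
$$
As long as $|w_i|\le n^2$, the denominator is $1+O(n^2\mu^{2n})$. Since $\sum_i|z_i|=O(1)$, induction shows that $|w_i|\le C(i+1)$ for all $i\le n$ and all large $n$. Thus the last term of~\eqref{eq_product} is $O(n\mu^{2n})$, and
$$
w_{i+1}-w_i=-a_1(z_i)+O\big((i+1)|z_i|+n^2\mu^{2n}\big).
$$
Fix $t\in(0,1)$. Over $i\le tn$ the error terms have bounded sum, and the average of $a_1(z_i)$ tends to $a$. Hence $w_{\lfloor tn\rfloor}/n\to-at$. Also $a_2(z_{\lfloor tn\rfloor})\to a$. By dominated convergence, the remaining sum in~\eqref{eq_product} equals
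$$
c^2n^2\mu^{2n}\Big(-\int_0^1a^2t\,dt+o(1)\Big),
$$
which completes the proof.
\end{proof}

\section{Smoothing the unstable Jacobian}

Let $C^r_*=B^r_{\infty,\infty}(M)$, $r\in\R$, be the H\"older-Zygmund spaces, with norms $\|\cdot\|_r$, and let $\|\cdot\|_\infty$ be the uniform norm. For positive non-integer $r$ we have $C^r_*=C^r$. We use the following standard facts~\cite{Ta,Tr}. For $r>0$,
\begin{equation}\label{eq_tame}
\|fg\|_r\le C_0\big(\|f\|_\infty\|g\|_r+\|f\|_r\|g\|_\infty\big).
\end{equation}
There are linear operators $S_k\colon C^0\to C^\infty$, $k\ge0$, uniformly bounded on each $C^r_*$, such that for $0<r<r'$
\begin{gather*}
\|g-S_kg\|_\infty\le C_02^{-rk}\|g\|_r,\qquad
\|g-S_kg\|_r\le C_02^{(r-r')k}\|g\|_{r'},\\
\|S_kg\|_{r'}\le C_02^{(r'-r)k}\|g\|_r .
\end{gather*}
Finally, $C^4_*$ is a real interpolation space between $C^0$ and $C^{9/2}$. Explicitly, $\|g\|_4\le C_0A$ provided that for every $k\ge0$
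\begin{equation}\label{eq_interp}
g=g'+g'',\qquad\|g'\|_\infty\le A2^{-4k},\quad\|g''\|_{9/2}\le A2^{k/2}.
\end{equation}

Fix $X_0$ and $\Omega$ as in Theorem~\ref{thm_flex}. Let $e^0_s,e^0_u$ span the strong distributions of $X_0$, with $|e_u^0|=1$ and $\Omega(X_0,e^0_s,e^0_u)=1$. A \emph{$\delta$-frame} is a $C^\infty$ pair $(e_s,e_u)$ which is uniformly $\delta$-close to $(e_s^0,e_u^0)$ and satisfies $\Omega(X_0,e_s,e_u)=1$.\footnote{If $M$ is oriented, these pairs are defined up to a common sign, which cancels in all the functions and operators we construct. If $M$ is not orientable, then $\Omega$, $H$, $u$, $s$, $q$, $b_{12}$ and $b_{21}$ take values in the flat orientation line bundle, and nothing else changes.} In Sections~4, 5 and~\ref{sec_flex}, the symbol $C_0$ denotes constants which depend only on $M,X_0,\Omega$ and the norms involved. Constants denoted by $C$ may also depend on the frame.

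Given a $\delta$-frame, define the $1$-form $\alpha$ by $\alpha(X_0)=1$ and $\alpha(e_s)=\alpha(e_u)=0$. For a function $H$ put
$$
X=X_0+Y_H,\qquad\text{where }\ \iota_{Y_H}\Omega=d(H\alpha).
$$
Then $X$ preserves $\Omega$, and $Y_H=(e_uH)e_s-(e_sH)e_u+HZ$ with $\iota_Z\Omega=d\alpha$. We call $H$ \emph{admissible} if $H\in C^6_*$ and $\|H\|_{11/2}$ is below a small threshold depending on the frame. Then $X$ is $C^{9/2}$ close to $X_0$, and hence Anosov. No constant below depends on $H$.

Define functions $b_{ij}$ by
$$
[e_s,X]=b_{11}e_s+b_{21}e_u,\qquad[e_u,X]=b_{12}e_s+b_{22}e_u\pmod X,
$$
and let $b_0=b_{11}-b_{22}$. Up to smooth functions of the $1$-jet of $H$, the functions $b_{11},b_{21},b_{12},b_{22}$ equal $e_se_uH$, $-e_s^2H$, $e_u^2H$, $-e_ue_sH$, respectively. So~\eqref{eq_tame} gives
\begin{equation}\label{eq_b}
\|b_{ij}\|_{7/2}\le C,\qquad\|b_{22}+e_ue_sH\|_4\le C,\qquad
\cN:=\max\|b_{ij}\|_4\le C_0\|H\|_6+C .
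\end{equation}
The matrix $(b_{ij})$ generates the action of $DX^t$ on $TM/\R X$. Let $ue_s+e_u$ and $e_s+se_u$ span the weak unstable and weak stable distributions of $X$ modulo $X$, and put $q=s/(1-su)$. These distributions depend continuously on $X$, so $|u|,|s|,|q|\le C_0\delta$. Invariance gives $Xs=b_{21}-b_0s-b_{12}s^2$ and
\begin{equation}\label{eq_riccati}
Xu=b_{12}+b_0u-b_{21}u^2,\qquad Xq=b_{21}-b_0q+2b_{21}uq .
\end{equation}
The expansion rate $\phi_H=b_{22}+b_{21}u$ has integral $\log\lambda_\gamma$ over each periodic orbit $\gamma$ of $X$. We write $f\sim g$ if $f$ and $g$ have equal integrals over all periodic orbits of $X$.

\begin{proposition}\label{prop_smoothing}
For every small $\delta$ and every $\delta$-frame there is a map $H\mapsto\Psi(H)$, defined on admissible functions and continuous from $C^{11/2}$ to $C^0$, such that
$$
\phi_H\sim\Psi(H)-e_ue_sH,\qquad
\|\Psi(H)\|_4\le C_0\delta\|H\|_6+C,\qquad\Psi(0)>0 .
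$$
\end{proposition}

\begin{lemma}\label{lemma_HK}
The functions $u,q,Xu,Xq$ have norm at most $C$ in $C^2_*$.
\end{lemma}

\begin{proof}
By time reversal, \eqref{eq_b} and~\eqref{eq_riccati}, it suffices to bound $s$. For $t\ge0$, let $\lambda_t(z)$ and $\mu_t(z)$ be the factors by which $DX^t(z)$ multiplies $ue_s+e_u$ and $e_s+se_u$ modulo $X$, the frame being continued along the orbit. Let $(c_t,d_t)$ be the second row of the matrix of $DX^t(z)$ modulo $X$. Then
$$
d_t=\frac{\lambda_t-\mu_t\,u\cdot(s\circ X^t)}{1-su}.
$$
Since $\mu_t\le C_0\lambda_t$, for small $\delta$ we have $d_t\asymp\lambda_t\asymp\|DX^t(z)\|$. The determinant of the matrix is $\nu/\nu\circ X^t$, where $\nu=\Omega(X,e_s,e_u)$. Moreover $s=-\lim c_t/d_t$. Differentiating $c_t/d_t$ in $t$, we obtain
$$
s=-\int_0^\infty f_t\,dt,\qquad f_t=\frac{\nu}{d_t^2}\cdot\frac{b_{21}}{\nu}\circ X^t .
$$

We claim that $|D^kX^t(z)|\le C\lambda_t(z)^k$ for $1\le k\le4$, in a fixed finite atlas. It is enough to treat integer times $n$, and we use induction on $k$. For $k\ge2$ the chain rule gives $D^kX^n(z)=\sum_{i<n}DX^{n-i-1}(X^{i+1}z)\,r_i$. Here $r_i$ is a combination, with bounded coefficients, of products of lower derivatives of $X^i$ of total order $k$. Hence $|D^kX^n|\le C\sum_{i<n}(\lambda_n/\lambda_i)\lambda_i^k\le C\lambda_n^k$, as claimed.

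It follows that for $0\le k\le3$
$$
|D^kd_t|\le C\lambda_t^{k+1},\qquad|D^k(1/d_t)|\le C\lambda_t^{k-1},\qquad|D^kf_t|\le C\lambda_t^{k-2}.
$$
In particular, the functions $1/d_t$ have a common Lipschitz constant $\ell$. Given a ball of small radius $h$, choose $t_0$ with $1/d_{t_0}=2\ell h$ at its center. Then $\lambda_{t_0}\asymp1/h$ on the whole ball. As $\lambda_t$ grows exponentially, on this ball
$$
\Big|D^3\int_0^{t_0}f_t\,dt\Big|\le C/h,\qquad\Big|\int_{t_0}^\infty f_t\,dt\Big|\le Ch^2 .
$$
So on each ball of radius $h$ the function $s$ is within $Ch^2$ of a quadratic polynomial. This property characterizes $C^2_*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_smoothing}]
\noindent{\bfseries Step 1: }{\it Approximating the slopes.}
Cover $M$ by finitely many flow boxes of $X_0$ based on smooth transverse discs, and take a subordinate smooth partition of unity $(\chi_l)$. The same discs define flow boxes of $X$, whose charts are uniformly $C^{9/2}$. Let $\kappa\in C_c^\infty(\R^3)$ have integral $1$ and vanishing moments of orders $1$ and $2$, and let $\kappa_j=2^{3j}\kappa(2^j\,\cdot)$. For a large integer $J$ put
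$$
u_0=0,\qquad u_j=\sum_l\kappa_{j+J}*(\chi_lu)\quad(j\ge1),
$$
where each convolution is taken in the corresponding flow box of $X$. Define $q_j$ in the same way. In a flow box $X$ commutes with convolution. So Lemma~\ref{lemma_HK} gives
\begin{equation}\label{eq_approx}
\|u_j-u\|_\infty+\|Xu_j-Xu\|_\infty\le C4^{-j},\qquad
\|u_j\|_{9/2}+\|Xu_j\|_{9/2}\le C2^{5j/2},
\end{equation}
and the same for $q_j$. Set $\eta_j=\|u_{j+1}-u_j\|_\infty+\|q_{j+1}-q_j\|_\infty\le C4^{-j}$. We fix $J$, depending on the frame, so that $\sum_j\eta_j\le C_0\delta\le1$. Then $|u_j|,|q_j|\le1$.

\smallskip
\noindent{\bfseries Step 2: }{\it A telescoping identity.}
Consider the expression
$$
L(v,w)=b_{22}+b_{21}v+w\,(Xv-b_{12}-b_0v+b_{21}v^2).
$$
We have $L(0,0)=b_{22}$, and $L(u_j,q_j)\to L(u,q)=\phi_H$ uniformly. Direct expansion gives
$$
L(u_{j+1},q_{j+1})-L(u_j,q_j)=\psi_j+X\big(q_j(u_{j+1}-u_j)\big),
$$
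where
\begin{align*}
\psi_j&=(q_{j+1}-q_j)R_j+(u_{j+1}-u_j)R_j^*,\\
R_j&=Xu_{j+1}-b_{12}-b_0u_{j+1}+b_{21}u_{j+1}^2,\\
R_j^*&=b_{21}-b_0q_j+b_{21}(u_j+u_{j+1})q_j-Xq_j .
\end{align*}
By~\eqref{eq_riccati} and~\eqref{eq_approx}, we have $|R_j|,|R_j^*|\le C4^{-j}$, and hence $\|\psi_j\|_\infty\le C2^{-4j}$. Therefore
$$
\phi_H\sim b_{22}+\psi,\qquad\psi=\sum_{j\ge0}\psi_j .
$$

\noindent{\bfseries Step 3: }{\it The norm of $\psi$.}
Fix $k\ge0$. For $j<k$, define $R_{j,k},R^*_{j,k},\psi_{j,k}$ by replacing $b_0,b_{12},b_{21}$ with $S_kb_0,S_kb_{12},S_kb_{21}$ in the formulae above. Then $\|\psi_j-\psi_{j,k}\|_\infty\le C_0\eta_j\cN2^{-4k}$. From~\eqref{eq_tame}, \eqref{eq_b} and~\eqref{eq_approx} we get
$$
\|R_{j,k}\|_\infty\le C4^{-j},\qquad\|R_{j,k}\|_{9/2}\le C2^{5j/2}+C_0\cN2^{k/2},
$$
and the same for $R^*_{j,k}$. Applying~\eqref{eq_tame} once more,
$$
\|\psi_{j,k}\|_{9/2}\le C2^{j/2}+C_0\eta_j\cN2^{k/2}.
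$$
Thus $\psi''=\sum_{j<k}\psi_{j,k}$ and $\psi'=\psi-\psi''$ satisfy~\eqref{eq_interp} with $A=C+C_0\delta\cN$. We conclude that $\|\psi\|_4\le C_0\delta\|H\|_6+C$.

\smallskip
\noindent{\bfseries Step 4: }{\it Continuity and positivity.}
The map $\Psi_0(H)=b_{22}+e_ue_sH+\psi$ has the first two required properties. The flow boxes and the functions $u,q,Xu,Xq$ depend continuously on $H$ in the uniform topology, and $\sum\psi_j$ converges uniformly in $H$. Hence $\Psi_0$ is continuous.

The averages of $\Psi_0(0)$ over periodic orbits of $X_0$ are bounded below by a positive constant. Periodic measures are dense among invariant measures, so a long time average of $\Psi_0(0)$ is positive. For a smooth function, the time average differs from the function by $X_0v$ with $v$ smooth. Approximating $\Psi_0(0)$ by a smooth function, we thus find $v\in C^\infty$ with $\Psi_0(0)+X_0v>0$. Put $\Psi(H)=\Psi_0(H)+Xv$.
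\end{proof}

\section{The linearized equation}

The operator $e_ue_s$ is not elliptic. We show that, modulo coboundaries, it nevertheless has an approximate right inverse which gains two derivatives.

\begin{proposition}\label{prop_linear}
For every $\eta>0$ there are $T>0$ and $C_1$ with the following property. For all small $\delta$ and every $\delta$-frame there are real linear operators such that
\begin{equation}\label{eq_decomp}
g=(R_+g)\circ X_0^{-T}+(R_-g)\circ X_0^{T}+R_0g+X_0B_1g+e_ue_sB_2g .
\end{equation}
Here $R_0,B_1,B_2$ are pseudodifferential of orders $-1,-1,-2$, the operators $R_\pm$ are bounded on every $C^r_*$, and
$$
\|R_\pm g\|_4\le\eta\|g\|_4+C\|g\|_3,\qquad\|B_2g\|_6\le C_1\|g\|_4+C\|g\|_3 .
$$
The constant $C$ may depend on $T$ and the frame, but $C_1$ is independent of the frame.
\end{proposition}

Recall that a classical pseudodifferential operator $Q$ of order $m$ maps $C^r_*$ to $C^{r-m}_*$. We need to know that the leading constant involves no derivatives of the symbol in the base variable.

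\begin{lemma}\label{lemma_symbol}
For $r,m\in\R$ there are $C_0$ and $l$ such that
$$
\|Qg\|_{r-m}\le C_0|Q|\,\|g\|_r+C_Q\|g\|_{r-1},
$$
where $|Q|$ is the supremum over $z\in M$ of the $C^l$ norm of the principal symbol of $Q$ on the unit sphere of $T_z^*M$.
\end{lemma}

\begin{proof}
Composing with powers of $1+\Delta$, we reduce to $m=0$ and $r=3/2$. Localize to a chart and expand the principal symbol in spherical harmonics. Modulo an operator of order $-1$, we get $Q=\sum_jf_j(z)Y_j(D)$. The norms of the Fourier multipliers $Y_j(D)$ on $C^{1/2}$ and $C^{3/2}$ grow polynomially in $j$. For any given $n$ and large $l$, we have $\|f_j\|_\infty\le C_0|Q|j^{-n}$ and $\|f_j\|_{3/2}\le C_Qj^{-n}$. Now apply~\eqref{eq_tame} to each term.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_linear}]
Let $\Sigma_+$ and $\Sigma_-$ be the annihilators in $T^*M\setminus0$ of the weak unstable and the weak stable distribution of $X_0$. Choose smooth even symbols $\chi_\pm$, homogeneous of degree $0$ and equal to $1$ near $\Sigma_\pm$, so that $\xi(e_s^0)\ne0$ on $\operatorname{supp}\chi_+$ and $\xi(e_u^0)\neq0$ on $\operatorname{supp}\chi_-$. Then $\chi_\pm=0$ near $\Sigma_\mp$. Let $\Pi_\pm$ have principal symbols $\chi_\pm$, and set
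$$
R_\pm g=\Pi_\pm(g\circ X_0^{\pm T}).
$$
All symbols in this proof are conjugated under $\xi\mapsto-\xi$, so all operators can be taken real.

\smallskip
\noindent{\bfseries Step 1: }{\it Contraction.}
Fix $\ell,\ell'>0$ with $|DX_0^Te_s^0|\le C_0e^{-\ell T}$ and $\|DX_0^{\pm T}\|\le C_0e^{\ell'T}$ for all $T>0$. Fix $\theta\in(0,1)$ with $\theta\ell'\le\ell$. Composition with $X_0^{\pm T}$ has norm at most $C_0e^{\ell T}$ on $C^\theta$. Since volume is preserved, the same holds on $B^\theta_{1,1}$, by interpolation between $L^1$ and $W^{1,1}$. It holds on $C^{-\theta}_*$ by duality, and therefore on $C^0_*$ by interpolation.

Given $T$, choose a smooth field $V$ so close to $e_s^0$ that $V_T=(X_0^T)_*V$ satisfies $|V_T|\le C_0e^{-\ell T}$. Let $Q$ have principal symbol $\chi_+/\xi(V)^4$, so that $|Q|\le C_0$. Then $Q'=\Pi_+-QV^4$ has order $-1$, and
$$
R_+g=Q\big((V_T^4g)\circ X_0^T\big)+Q'(g\circ X_0^T).
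$$
Apply Lemma~\ref{lemma_symbol} to $V_T^4\colon C^4_*\to C^0_*$ and to $Q\colon C^0_*\to C^4_*$. This gives
$$
\|R_+g\|_4\le C_0e^{\ell T}e^{-4\ell T}\|g\|_4+C\|g\|_3 .
$$
The operator $R_-$ is treated symmetrically. We fix $T$ with $C_0e^{-3\ell T}\le\eta$.

\smallskip
\noindent{\bfseries Step 2: }{\it The elliptic region.}
The maps $g\mapsto(R_\pm g)\circ X_0^{\mp T}$ are conjugates of $\Pi_\pm$ by the flow, so they are pseudodifferential. Let $1-\chi$ be the principal symbol of their sum. The sets $\Sigma_\pm$ are flow invariant, hence $\chi$ vanishes near
$$
\Sigma_+\cup\Sigma_-=\{\xi:\ \xi(X_0)=0,\ \xi(e^0_s)\xi(e^0_u)=0\}.
$$
Consequently, for small $\delta$, the function $d(\xi)=|\xi|^2\xi(X_0)^2+\xi(e_s)^2\xi(e_u)^2$ has a positive lower bound on the unit covectors in $\operatorname{supp}\chi$, independent of the frame. Let $B_1$ and $B_2$ have principal symbols
$$
-i\chi\,|\xi|^2\xi(X_0)/d(\xi)\qquad\text{and}\qquad-\chi\,\xi(e_s)\xi(e_u)/d(\xi).
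$$
Then $X_0B_1+e_ue_sB_2$ has principal symbol $\chi$, so the operator $R_0$ defined by~\eqref{eq_decomp} has order $-1$. Since $|B_2|$ is bounded independently of the frame, Lemma~\ref{lemma_symbol} gives the last estimate.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem~\ref{thm_rigid}}\label{sec_rigid}

After rescaling time and passing to a finite cover, the flow is synchronized and $E^s,E^u$ are oriented. At a periodic point $p$, the return map is $C^{4+\LL}$, the return time is $C^{3+\LL}$, and $\tau(0)=-\log\mu$. Substituting Propositions~\ref{prop_sums} and~\ref{prop_mult} into~\eqref{eq_identity}, we obtain
$$
c_0+c_1\mu^n+\big(2a-K(p)\big)nI_n=\tfrac12a^2c^2n^2\mu^{2n}+o(n^2\mu^{2n}).
$$
Recall that $I_n/\mu^n\to c\neq0$. Comparing the terms of order $1$, $n\mu^n$, $\mu^n$ and $n^2\mu^{2n}$ in turn, we find $c_0=0$, $K(p)=2a$, $c_1=0$ and $a=0$. Thus $K(p)=0$ for all $p$, and $E^s\oplus E^u$ is $C^1$ by Theorem~\ref{thm_FH}. The weak distributions are $C^1$, and therefore so are $E^s$ and $E^u$.

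We finish as in~\cite{Fou}. The $C^1$ Livshits theorem gives a nowhere vanishing $C^1$ field $V^u\in E^u$ which $DX^t$ multiplies by $e^t$. Define $V^s\in E^s$ by $\Omega(X,V^s,V^u)=1$, where $\Omega$ is the invariant volume form. Then $DX^t$ multiplies $V^s$ by $e^{-t}$. The field $[V^u,V^s]$ is continuous and invariant, so it is a constant multiple of $X$. Hence $X,V^s,V^u$ span a Lie algebra isomorphic to $\mathfrak{sl}_2(\R)$ or $\mathfrak{sol}$, and $M$ is a compact quotient of the corresponding simply connected group. So a finite cover of the flow is $C^1$ conjugate to an algebraic flow. Finally, a conjugacy between transitive $C^r$ Anosov $3$-flows which matches all multipliers is $C^{r-\eps}$~\cite{dlL}; see also~\cite{GRH}. \qed

\subsection{Proof of Theorem~\ref{thm_flex}}\label{sec_flex}

We will choose $\eta$, then $\delta$ and a $\delta$-frame, and then $\eps$, and we use the operators of Proposition~\ref{prop_linear}. Let $g\in C^4_*$ satisfy $\|g\|_{7/2}\le\eps$. For small $\eps$ the function $H=B_2g$ is admissible and $\|Y_H\|_{9/2}\le C\eps$. Put $X=X_0+Y_H$, $\Theta_\pm=X_0^{\mp T}\circ X^{\pm T}$ and
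$$
\Xi(g)=\Psi(H)+(R_+g)\circ\Theta_++(R_-g)\circ\Theta_-+R_0g-Y_HB_1g .
$$
We have $f\sim f\circ X^{\pm T}$ for every $f$, and $X_0B_1g\sim-Y_HB_1g$. Hence Proposition~\ref{prop_smoothing} and~\eqref{eq_decomp} give
\begin{equation}\label{eq_main}
\phi_H\sim\Xi(g)-g .
\end{equation}
We look for $g$ which makes the right-hand side smooth and positive.

The map $\Xi$ is continuous from $C^{7/2}$ to $C^0$, and $\Xi(0)=\Psi(0)>0$. So $\Xi(g)-g>0$ if $\eps$ is small.

The maps $\Theta_\pm$ are the time $\pm T$ maps of the non-autonomous field $(X_0^t)^*Y_H$, whose $C^{9/2}$ norm is at most $C\eps$ for $|t|\le T$. For small $\eps$, composition with $\Theta_\pm$ therefore has norm at most $C_0$ on $C^0$ and on $C^{9/2}$, and hence on $C^4_*$. Also $\|Y_HB_1g\|_4\le C\eps\|g\|_4$ and $\|R_0g\|_4\le C$. Altogether,
$$
\|\Xi(g)\|_4\le\big(C_0\eta+C_0C_1\delta+C\eps\big)\|g\|_4+C .
$$
The operators $1-S_k$ have norm at most $C_0$ on $C^4_*$. Choosing the parameters in the stated order, we achieve
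$$
\|(1-S_k)\Xi(g)\|_4\le\tfrac12\|g\|_4+A
$$
with $A$ independent of $k$ and $\eps$. The set
$$
\cK=\{g:\ \|g\|_4\le2A,\ \|g\|_{7/2}\le\eps\}
$$
is convex and compact in $C^{7/2}$. For $g\in\cK$ we have $\|(1-S_k)\Xi(g)\|_{7/2}\le C2^{-k/2}$, so $(1-S_k)\Xi$ maps $\cK$ into itself when $k$ is large. This map is continuous, because the $C^0$ and $C^{7/2}$ topologies agree on $\cK$. By the Schauder theorem it has a fixed point $g$. Then
$$
\sigma:=\Xi(g)-g=S_k\Xi(g)
$$
is positive and $C^\infty$.

The Anosov field $X/\sigma$ is $C^5_*$ and preserves $\sigma\Omega$. By~\eqref{eq_main}, its period along a closed orbit $\gamma$ of $X$ is $\int_\gamma\sigma\,dt=\log\lambda_\gamma$. So it is synchronized, and its invariant volume has maximal entropy. Since $Y_H$ is $O(\eps)$ in $C^{9/2}$ and bounded in $C^5_*$ independently of $\eps$, it tends to $0$ in $C^r$ as $\eps\to0$, for every $r<5$.

The last assertion follows from structural stability and Asaoka's theorem that every transitive codimension one Anosov flow is orbit equivalent to a $C^\infty$ Anosov flow preserving a $C^\infty$ volume~\cite{A08}. \qed

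\subsection{Proof of Theorem~\ref{thm_srb}}

Assume (2). Then one of the bundles $TM/E^{0s}$ and $E^{0u}/\R X$ is smooth. A long time average $\sigma$ of its expansion rate is smooth and positive, and $X/\sigma$ is synchronized. This proves (1). Moreover, a $C^2$ weak foliation of an Anosov $3$-flow is transversely projective, and this forces the flow to be orbit equivalent to an algebraic one up to finite covers; see~\cite[Section~4]{Gh93} and~\cite{Ba}.

It remains to show that (1) implies (2). Time changes preserve the weak distributions, so we may assume that $X^t$ is synchronized and that $E^s,E^u$ are oriented.

\begin{lemma}\label{lemma_propagation}
There is $k_0$ such that the following holds for $k\ge k_0$. If $E^{0s}$ is $C^k$ along the weak unstable leaf of one periodic orbit $\gamma$, then $E^{0s}$ is $C^{k-1}$. The same holds with stable and unstable interchanged.
\end{lemma}

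\begin{proof}
Let $s$ be the slope of $E^{0s}$ in a smooth frame close to the Anosov splitting. It is a $C^1$ function. Let $\partial$ be the arc length derivative along strong unstable leaves, and choose $T$ such that the expansion $\lambda_T$ of $E^u$ under $X^T$ is at least $2$. Invariance reads $s(X^Tz)=G(z,s(z))$, where $G$ is smooth near the graph of $s$. Choose $k_0\ge3$ with $2^{-k_0}|\partial_sG|\le\frac12$ on this graph.

Let $W$ be the union of the strong unstable arcs of radius $1$ centered on $\gamma$. Put $W_n=X^{nT}W$ and $A_n=1+\sup_{W_n}|\partial^ks|$. Since $\partial s$ is bounded, the Landau-Kolmogorov inequality gives $|\partial^js|\le CA_n^{(j-1)/(k-1)}$ on $W_n$ for $1\le j\le k$. By the chain rule, the difference
$$
(\partial^ks)\circ X^T-\lambda_T^{-k}\,\partial_sG\;\partial^ks
$$
is a combination, with bounded coefficients, of products $\prod_l\partial^{j_l}s$ with $1\le j_l<k$ and $\sum j_l\le k$. In each such product $\sum(j_l-1)\le k-2$. Hence
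$$
A_{n+1}\le\tfrac12A_n+CA_n^{(k-2)/(k-1)},
$$
and the sequence $A_n$ is bounded. The leaf $\bigcup W_n$ is dense. By the Arzel\`a-Ascoli theorem, $s$ is uniformly $C^{k-1+\operatorname{Lip}}$ along all strong unstable leaves. It is also uniformly smooth along weak stable leaves, so Journ\'e's lemma~\cite{J} shows that it is $C^{k-1}$.
\end{proof}

Let $\rho_\gamma=-\log\mu_\gamma/\log\lambda_\gamma$. By synchronization, this is the mean contraction rate along $\gamma$. Suppose first that $\rho_\gamma$ does not depend on $\gamma$. Section~2.1, applied to the reversed flow, shows that it equals the topological entropy, which is $1$. Then $X^t$ preserves a smooth volume by the Livshits theorem, and Theorem~\ref{thm_rigid} gives (2).

Otherwise, by density of periodic measures, the numbers $\rho_\gamma$ are dense in a nondegenerate compact interval $J\subset(0,\infty)$. Fix an integer $m>1+\max_{\rho\in J}\max(\rho,1/\rho)$, and let $k\ge m(m+1)$ be arbitrary.

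\smallskip
\noindent{\bfseries Step 1: }{\it Linearization.}
By Sternberg's theorem~\cite{St}, there is $l=l(k,J)\ge k$ such that the return map of $\gamma$ is $C^k$ linearizable whenever $\rho_\gamma$ is not a ratio of two integers in $[1,l]$. This excludes finitely many values, so such an orbit $\gamma$ exists. Thus $F(x,y)=(\mu x,\lambda y)$. With $\theta=\max(\mu,\lambda^{-1})$, the choice of $m$ gives $\theta^m<\mu/\lambda$.

All monomials of degree $1,\dots,k$ are coboundaries. After subtracting them, $\tau-\log\lambda$ has zero $k$-jet, and Taylor's formula in each variable gives
$$
\tau-\log\lambda=\sum_{j<m}\big(y^j\alpha_j(x)+x^j\alpha_j^*(y)\big)+O(|xy|^m),
$$
where $\alpha_j,\alpha_j^*\in C^{k-j}$ have zero $(k-j)$-jets. The term $y^j\alpha_j(x)$ is the coboundary of $-y^j\sum_{i\ge0}\lambda^{ij}\alpha_j(\mu^ix)$. This series converges in $C^m$, because $\lambda^j\mu^{k-j}\le(\lambda\mu^m)^m<1$. The terms $x^j\alpha^*_j(y)$ are treated symmetrically. So the original return time has the form
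$$
\tau=\log\lambda+v\circ F-v+O(|xy|^m),\qquad v\in C^m .
$$

\noindent{\bfseries Step 2: }{\it The product of the slopes vanishes.}
In these coordinates write $U=e^\beta(u,1)$ and $\omega=e^{\beta^*}(-s,1)$. Along a passage $x_iy_i=O(\theta^n)$, and~\eqref{eq_identity} becomes
\begin{equation}\label{eq_diss}
\log\big(1-(\mu/\lambda)^nu(z_0)s(z_n)\big)=f_1(x_n)+f_2(y_0)+O(n\theta^{mn}).
\end{equation}
Here $f_1=(v-\beta^*)|_{\Gamma^s}$ and $f_2=-(v+\beta)|_{\Gamma^u}$ are $C^m$ functions of $x$ and of $y$, respectively. Letting $n\to\infty$ gives $f_1(0)+f_2(0)=0$, so we may assume that both values vanish.

We have $x_n/\mu^n\to x_{\rm in}$ and $\lambda^ny_0\to y_{\rm out}$. Hence $f_1(x_n)$ is either $O(\theta^{mn})$ or asymptotic to a nonzero multiple of $\mu^{in}$ with $1\le i<m$. Likewise, $f_2(y_0)$ is either $O(\theta^{mn})$ or asymptotic to a nonzero multiple of $\lambda^{-jn}$ with $1\le j<m$. If $u(x_{\rm in},0)s(0,y_{\rm out})\ne0$, the left-hand side of~\eqref{eq_diss} is asymptotic to a nonzero multiple of $(\mu/\lambda)^n$, which dominates the error term. By the choice of $\gamma$, the numbers $\mu^i$, $\lambda^{-j}$ and $\mu/\lambda$ are distinct. So the largest term in~\eqref{eq_diss} cannot cancel, a contradiction. Therefore
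$$
u(x,0)\,s(0,y)=0\quad\text{for all small }x,y .
$$

\noindent{\bfseries Step 3: }{\it Conclusion.}
One of the two factors vanishes identically. If $s(0,\cdot)=0$, then $E^{0s}$ is spanned by $X$ and $\partial_x$ along the $y$-axis. By invariance it is $C^{k-1}$ along the weak unstable leaf of $\gamma$. For large $k$, Lemma~\ref{lemma_propagation} then shows that $E^{0s}$ is $C^{k-2}$. If $u(\cdot,0)=0$, the same holds for $E^{0u}$. One of the two cases occurs for infinitely many $k$, which proves (2). \qed

\subsection{Proof of Corollary~\ref{cor_torus}}

(1) It suffices to show that $f$ has the same multipliers as its linear model and to apply~\cite{dlL}. Passing to $f^2$, we may assume that the orientations of $E^s$ and $E^u$ are preserved. A long Birkhoff average of the given $C^{3+\LL}$ function is positive. The suspension of $f$ under this roof is a synchronized volume-preserving $C^3$ flow. On pieces of $\T^2$ its return maps are $C^{4+\LL}$ and its return times are $C^{3+\LL}$. Nothing more was used in Section~\ref{sec_rigid} to prove that $K(p)=0$, so Theorem~\ref{thm_FH} applies.

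By Stokes' theorem a contact flow has no closed transverse surface. Hence the flow is a constant-roof suspension, and its periods are the values of a class in $H^1(M;\R)\cong\R$. They are therefore proportional to the periods under $f$. So $\log J^uf$ is cohomologous to a constant. This constant is the topological entropy, because $-\log J^uf$ has zero pressure. Thus the unstable multipliers are those of the linear model, and by area preservation so are the stable ones.

(2) Apply Proposition~\ref{prop_smoothing} with $H=0$ to the unit suspension $X_0$ of $f$. The restriction of $\int_0^1\Psi(0)\circ X_0^t\,dt$ to $\T^2$ is $C^4_*$ and has the same periodic sums as $\log J^uf$. The Livshits theorem completes the proof. \qed

\appendix

\section{Normal forms}\label{app}

The classes $C^{k+\LL}$, $k\ge1$, are closed under products, composition and inversion. If $g\in C^{k+\LL}$ vanishes on $\{x=0\}$, then $g/x=\int_0^1\partial_xg(tx,y)\,dt$ is $C^{k-1+\LL}$. We also use the following observation. Suppose that a continuous function $h$ on a compact interval satisfies
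\begin{equation}\label{eq_modulus}
h=c\cdot(h\circ f)+r,
\end{equation}
where $f$ is a contraction, $c$ is Lipschitz with $\sup|c|<1$, and $r\in C^{0+\LL}$. Then $h\in C^{0+\LL}$, because the moduli of continuity satisfy $m_h(t)\le\sup|c|\,m_h(t)+Ct+m_r(t)$.

\begin{proof}[Proof of Proposition~\ref{prop_normal}]
\noindent{\bfseries Step 1: The cubic terms and the axes.}
A polynomial change of coordinates removes the non-resonant terms of degrees $2$ and $3$:
$$
F(x,y)=\big(\mu x(1-axy),\ \mu^{-1}y(1+a'xy)\big)+O(|z|^4).
$$
Since $F$ has no quadratic terms, $\partial_x\partial_y(v\circ F-v)(0)=0$ for every $v\in C^2$. By area preservation, $\log\det DF=2(a'-a)xy+O(|z|^3)$ is such a coboundary. Hence $a'=a$.

The stable curve of $p$ is the graph of a $C^4$ function $l(x)=O(x^4)$. Differentiating $F_2(x,l(x))=l(F_1(x,l(x)))$ four times gives an equation~\eqref{eq_modulus} for $l^{(4)}$ with $c(0)=\mu^5$. So $l\in C^{4+\LL}$. Similarly, the unstable curve is a $C^{4+\LL}$ graph $x=l^*(y)=O(y^4)$. In the coordinates $(x-l^*(y),y-l(x))$ the map $F$ is still $C^{4+\LL}$, has the same $3$-jet, and preserves both axes.

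Let $A$ be the matrix of $DF$ in the present coordinate frame. It is $C^{3+\LL}$, we have $A_{12}(0,y)=A_{21}(x,0)=0$, and
\begin{equation}\label{eq_A}
A=\begin{pmatrix}\mu(1-2axy)&-\mu ax^2\\ \mu^{-1}ay^2&\mu^{-1}(1+2axy)\end{pmatrix}+O(|z|^3).
\end{equation}

\noindent{\bfseries Step 2: The coordinates.}
For $g\in C^{3+\LL}$ with $g(0)=0$, put
$$
v_g(x,y)=\sum_{j\ge0}g\big(F^j(x,0)\big)-\sum_{j\ge1}g\big(F^{-j}(0,y)\big).
$$
Both series converge in $C^3$, and their third derivatives satisfy equations of the form~\eqref{eq_modulus}. Hence $v_g\in C^{3+\LL}$. The function $g+v_g\circ F-v_g$ vanishes on both axes.

Write $F=(\mu xe^P,\mu^{-1}ye^Q)$. Then $P,Q\in C^{3+\LL}$ have $2$-jets $-axy$ and $axy$, and so $v_P,v_Q=O(|z|^3)$. Take $(xe^{v_P},ye^{v_Q})$ as new coordinates. This replaces $P$ by $P+v_P\circ F-v_P$ and $Q$ by $Q+v_Q\circ F-v_Q$, which proves (1). For (2), apply the construction to $g-g(0)$ and divide by $xy$.

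We keep the frame of Step~1. The last change of coordinates is $\operatorname{Id}+O(|z|^4)$ and preserves the axes. So $A$, as a function of the new coordinates, retains all the properties listed above.

\smallskip
\noindent{\bfseries Step 3: The frame.}
Consider the equations
\begin{align*}
\mu A_{22}(0,y)\,h_1(y/\mu)&=A_{11}(0,y)\,h_1(y)+\partial_xA_{12}(0,y),\\
A_{22}(x,0)\,h_2(x)&=\mu^{-1}A_{11}(x,0)\,h_2(\mu x)-\partial_yA_{21}(x,0).
\end{align*}
Each has the form $h(t)=c(t)h(\mu t)+r(t)$ with $c,r\in C^2$, $c(0)=\mu$ and $r=O(t^2)$. Iteration gives $C^2$ solutions $h_1,h_2=O(t^2)$. Put $\bar u=xh_1(y)$ and $\bar s=yh_2(x)$, and change the frame by $G=\left(\begin{smallmatrix}1&\bar u\\ \bar s&1\end{smallmatrix}\right)$. The new matrix $N=(G\circ F)^{-1}AG$ is $C^2$ and equals $A+O(|z|^3)$. With $d=(1-\bar u\bar s)\circ F$, we have
\begin{align*}
d\,N_{12}&=A_{11}\bar u+A_{12}-(\bar u\circ F)(A_{21}\bar u+A_{22}),\\
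d\,N_{21}&=A_{21}+A_{22}\bar s-(\bar s\circ F)(A_{11}+A_{12}\bar s),\\
d\,N_{22}&=A_{22}+A_{21}\bar u-(\bar s\circ F)(A_{11}\bar u+A_{12}).
\end{align*}
By the equation for $h_1$, both $N_{12}$ and $\partial_xN_{12}$ vanish on $\{x=0\}$. Hence $N_{12}/x^2$ is continuous. Likewise $N_{21}/y^2$ is continuous. By~\eqref{eq_A}, their values at the origin are $-\mu a$ and $\mu^{-1}a$.

Finally, each of $\bar u$, $\bar u\circ F$, $A_{12}$ is $x$ times a $C^2$ function, and each of $\bar s$, $\bar s\circ F$, $A_{21}$ is $y$ times a $C^2$ function. Therefore $\log N_{22}=\log A_{22}+xy\,\zeta_0$ with $\zeta_0\in C^2$. We have $\zeta_0(0)=0$ because $N-A=O(|z|^3)$. This proves (3) with $g_0=\log A_{22}$.
\end{proof}

\end{document}
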